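\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Claim}{Claim}[Thm]
\newtheorem{Problem}{Problem}
\newenvironment{conds}{\begin{list}{}{\leftmargin=8ex\labelwidth=6ex\labelsep=1.4ex\itemsep=0pt}}{\end{list}}
\newcommand{\cond}[1]{\refstepcounter{equation}\item[{\rm(\theequation)}]\label{#1}}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\EE}{\mathbb E}
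\newcommand{\PP}{\mathbb P}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\seq}[1]{\langle#1\rangle}
\newcommand{\restr}{\mathbin{\upharpoonright}}

\title{A model of $\gb=\gs=\aleph_1<\ga$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is consistent, relative to ZFC, that the bounding number $\gb$ and the splitting number $\gs$ are $\aleph_1$ while the almost disjointness number $\ga$ is $\aleph_2$ (Theorem \ref{main}). This answers a question of Brendle and Raghavan.

The main step is that, under CH, every maximal almost disjoint family is destroyed by a proper forcing which adds neither dominating nor unsplit reals (Theorem \ref{destroy}). This answers a question of Brendle, Guzm\'an, Hru\v s\'ak and Raghavan.
\end{abstract}
\begin{center}
bounding number, splitting number, mad family,\\ finitely additive measure, side conditions
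\end{center}

\section{Introduction}
In the Cohen model the continuum is large, but $\gb$, $\gs$ and $\ga$ are all $\aleph_1$. The first two values have a soft explanation: the ground model reals stay unbounded and splitting. The third is obtained by constructing a special maximal almost disjoint (mad) family. Whether $\ga=\aleph_1$ can be derived is therefore a natural test for axioms which describe this model.

The weak Freese-Nation property of $\mathcal P(\omega)$ passes this test \cite{FGS}, and so, under additional hypotheses, does its weakening SEP \cite{FG}. J.~Brendle and S.~Fuchino \cite{BF} strengthened the homogeneity principles of \cite{JSS} to principles $\mathrm{HP}(\aleph_2)$ and $\mathrm{IP}(\aleph_2,\lambda)$, which make $\gb$ and several of its variants equal to $\aleph_1$. Their first open problem is whether these principles give $\ga=\aleph_1$.

Behind this lies a more basic question. Is any structural axiom needed, or do small unbounded and splitting families already produce a small mad family? J.~Brendle and D.~Raghavan \cite{BR} asked whether $\gb=\gs=\aleph_1$ implies $\ga=\aleph_1$.

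S.~Shelah \cite{Sh84} proved the consistency of $\aleph_1=\gb<\ga$, but his forcing adds unsplit reals. So do the later forcings of \cite{Br} and \cite{GK}. In Shelah's models of $\gd<\ga$ \cite{Sh04}, $\gb$ is at least $\aleph_2$. J.~Brendle, O.~Guzm\'an, M.~Hru\v s\'ak and D.~Raghavan \cite{BGHR} destroyed Shelah-Stepr\=ans mad families without adding dominating or unsplit reals, and asked whether, under CH, a proper forcing can do this to an arbitrary mad family. In the other direction, J.\,J.~Pelayo-G\'omez \cite{PG} recently solved Roitman's problem by proving that $\gd=\aleph_1$ implies $\ga=\aleph_1$. Recall that $\gb,\gs\le\gd$. We show that his hypothesis cannot be weakened to $\gb=\gs=\aleph_1$.

\begin{Thm}\label{main}
Assume {\rm GCH}. There is a proper $\aleph_2$-c.c.\ poset which forces $\gb=\gs=\aleph_1$ and $\ga=\gc=\aleph_2$.
\end{Thm}

\begin{Thm}\label{destroy}
Assume {\rm CH}. Every infinite mad family is destroyed by a proper poset which adds no dominating real and no unsplit real.
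\end{Thm}

We build a finitely additive measure on $\omega$ which vanishes on the given family, and force in the manner of Mathias with reservoirs of positive measure. If reservoirs could be shrunk freely, the generic real would be unsplit. To prevent this, a condition may promise, for a countable model $N$ and a set $S$ splitting over $N$, that its reservoir contains a positive measure of pairs $x\in S$, $x'\notin S$ which look alike to $N$. Several promises combine into one promise about tuples. Most of the work goes into choosing the distribution of the pairs so that promises made at different models can be amalgamated.

The measure is built in Section \ref{sec-measure}, by a method modelled on Mokobodzki's construction of medial limits \cite{Me}.

Section \ref{sec-tests} introduces \emph{tests}, which generalize reservoirs and form a compact space. They are an asymptotic form of positive definite functions on a semilattice, or of the pseudo-expectations used in sum-of-squares arguments.

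In Sections \ref{sec-part} and \ref{sec-doub} we find the distribution of the pairs. Here we adapt the compact extensions and relatively independent joinings of H.~Furstenberg \cite{Fu} and R.~Zimmer \cite{Zi}. The repeated doubling of tuples resembles the cube construction of \cite{HK}. No result from ergodic theory is assumed.

Section \ref{sec-forcing} contains the forcing. Its side conditions are a variant of S.~Todor\v cevi\'c's matrices of models \cite{To}.

Both theorems are proved in Section \ref{sec-iter}. The property we preserve combines block-splitting \cite{KW} with the club-splitting of \cite{BR}. Section \ref{sec-problems} lists some remaining problems.

\section{A measure vanishing on an almost disjoint family}\label{sec-measure}
``Almost all'' means all but finitely many. A sequence $\seq{u_k:k\in\omega}$ of nonempty finite subsets of $\omega$ is \emph{admissible} if $\min u_k\to\infty$. For $S\subseteq\omega$ put $S^0=S$ and $S^1=\omega\setminus S$. We say that $S$ \emph{block-splits} the sequence if, for each $i<2$, infinitely many $u_k$ are contained in $S^i$. It block-splits a set $N$ if it block-splits all admissible sequences in $N$. Every countable $N$ is block-split by some $S$.

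Until the end of Section \ref{sec-forcing} we assume CH and fix
\begin{itemize}\itemsep=0pt
\item an infinite almost disjoint family $\cA\subseteq[\omega]^\omega$;
\item a sequence $\bar S=\seq{S_\delta:\delta<\omega_1}$ of subsets of $\omega$;
\item a continuous increasing chain $\seq{M_\alpha:\alpha<\omega_1}$ of countable elementary submodels of $\cH(\aleph_1)$ with union $\cH(\aleph_1)$.
\end{itemize}
Borel objects are identified with their codes. For large regular $\chi$, a countable $N\prec\cH(\chi)$ is \emph{suitable} if it contains these three objects and the system of measures to be fixed in Lemma \ref{tower}. We then write $\delta_N=N\cap\omega_1$, and have $N\cap\cH(\aleph_1)=M_{\delta_N}$.

A \emph{block} is a finitely supported probability measure on $\omega$. In a \emph{block sequence} $\seq{\nu_n}$ we require $\max\supp\nu_n<\min\supp\nu_{n+1}$. A set $Z$ of blocks is \emph{positive} if for all finite $F\subseteq\cA$, $\varepsilon>0$ and $m\in\omega$ there is $\nu\in Z$ with $\min\supp\nu>m$ and $\nu(\bigcup F)<\varepsilon$. A \emph{column} is a block sequence for which $v(A)=\lim_n\nu_n(A)$ exists for all $A\in\cA$. A \emph{fan} is a sequence of columns whose limits $v_i$ tend to $0$ pointwise on $\cA$. A set which contains infinitely many terms of each column of a fan is clearly positive.

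\begin{Lemma}\label{fan}
If $Z_0\supseteq Z_1\supseteq\cdots$ are positive, there is a fan each of whose columns is almost contained in every $Z_k$. Hence some positive block sequence is almost contained in every $Z_k$.
\end{Lemma}
\begin{proof}
Every block sequence has a subsequence which is a column whose limit has countable support. Indeed, for $k=1,2,\dots$ proceed as follows. As long as some $A\in\cA$ not yet treated has $\limsup_n\nu_n(A)>1/k$, pass to a subsequence on which $\nu_n(A)$ has a limit greater than $1/k$. By almost disjointness these limits add up to at most $1$, so this stops after finitely many steps. At the end take a diagonal subsequence.

Now suppose that $v_j$, $j<i$, have been found and their supports enumerated. Let $F_i$ consist of the first $i$ members of each of these supports. Take a block sequence with $\nu_n\in Z_n$ and $\nu_n(\bigcup F_i)\to0$, and thin it out to a column with limit $v_i$. For each $A$ we get $v_i(A)=0$ for almost all $i$.

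For the last assertion, choose the $n$-th term in $Z_n$ and visit each column infinitely often.
\end{proof}

\begin{Lemma}\label{tower}
There are positive block sequences $\seq{\mu^\xi_n:n\in\omega}$, $\xi<\omega_1$, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[\rm(a)] If $\xi<\zeta$, almost all $\mu^\zeta_n$ are convex combinations of the $\mu^\xi_m$.
\item[\rm(b)] For every bounded $f:\omega\to\mathbb R$, the limit $\mu(f)=\lim_n\mu^\xi_n(f)$ exists for all large $\xi$. The finitely additive measure $\mu$ vanishes on $\cA$.
\item[\rm(c)] Let $K\subseteq\mathcal P(\omega)$ be compact, and let $f_B:\omega\to[0,1]$ for $B\in K$ be such that each $f_B(x)$ is continuous in $B$. If $\sup_B\mu(f_B)<c$, then for all large $\xi$ we have $\sup_B\mu^\xi_n(f_B)<c$ for almost all $n$.
\item[\rm(d)] Suppose that $N$ is suitable and $S=S_{\delta_N}$ block-splits $N$. Then $\mu(f1_S)=\mu(f)/2$ for all bounded $f\in N$. Moreover, if $\seq{u_x:x\in\omega}\in N$ is admissible, the set of $x$ such that $\{x\}\cup u_x$ meets both $S^0$ and $S^1$ is $\mu$-null.
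\end{enumerate}
\end{Lemma}
\begin{proof}
By (a), a limit which exists at level $\xi$ exists and has the same value at all later levels. Positivity then gives $\mu(A)=0$ for $A\in\cA$. Start with the point masses. By CH there are $\aleph_1$ tasks for (b) and (c), with $c$ rational, and we assign them to the successor stages.

At such a stage let $\seq{\nu_n}$ be the current sequence. The sets $Y$ for which $\{\nu_n:n\in Y\}$ is positive form a coideal. It is selective, because by Lemma \ref{fan} a decreasing sequence of its members has a diagonalization which visits every column of a fan infinitely often. So Mathias' theorem \cite{Ma} applies: for each Borel $\cD\subseteq[\omega]^\omega$ the coideal contains a $Y$ such that $[Y]^\omega$ is contained in $\cD$ or disjoint from $\cD$. For a task (b), this gives a positive subsequence on which $\nu_n(f)$ converges.

For a task (c), use the closed set
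\[\cD=\{Y:\exists B\in K\ \forall n\in Y\ \nu_n(f_B)\ge c\}.\]
If $[Y]^\omega\subseteq\cD$, pass to the subsequence on $Y$. Then $\mu(f_B)\ge c$ for some $B$. Otherwise the continuous functions $B\mapsto(\nu_n(f_B)-c)^+$, $n\in Y$, tend to $0$ pointwise and boundedly, hence weakly in $C(K)$. By Mazur's theorem, every infinite subset of $\{\nu_n:n\in Y\}$ has, for each $\varepsilon>0$, a convex combination $\nu$ with $\sup_B\nu(f_B)<c+\varepsilon$. Take a fan in $\{\nu_n:n\in Y\}$. Form a block sequence of such combinations, with $\varepsilon\to0$, each taken from a single column and using every column infinitely often. This sequence is positive, since successive convex combinations from a column have the same limit as the column. Statement (c) follows by considering a slightly smaller rational $c$.

At a limit stage $\delta$ choose $\xi_k\nearrow\delta$, and list the admissible sequences in $M_\delta$ as $u^0,u^1,\dots$. Let $C_k$ be the set of blocks supported above $k$ which, for every $j\le k$, are convex combinations of blocks of level $\xi_j$. These sets are positive and decreasing. For $i<2$ let
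\[Z^i_k=\{\nu\in C_k:\{x\}\cup u^j_x\subseteq S^i_\delta\text{ for all }x\in\supp\nu\text{ and }j\le k\}.\]
If all $Z^i_k$ are positive, obtain level $\delta$ by applying Lemma \ref{fan} to the sets $\frac12Z^0_k+\frac12Z^1_k\subseteq C_k$. If not, apply it to the $C_k$.

Suppose that $N$ is as in (d) and $\delta=\delta_N$. Then $N$ contains a fan of blocks of level $\xi_k$. For each of its columns $\seq{\nu_n}$, the sets $\bigcup\{\{x\}\cup u^j_x:x\in\supp\nu_n,\ j\le k\}$ form an admissible sequence in $N$. Thus $Z^i_k$ contains infinitely many terms of each column, and the first case occurred. The second part of (d) follows at once. So does the first, since for $f\in N$ the limit in (b) exists at some level below $\delta$.
\end{proof}

We need some room for random choices. Let $\Omega=\omega\times[0,1]$ and $J^\xi_n=\supp\mu^\xi_n$. The sets $\Omega^\xi_n=J^\xi_n\times[0,1]$ are the \emph{boxes of level $\xi$}. We give $\Omega^\xi_n$ the product of $\mu^\xi_n$ and Lebesgue measure, and write $\EE^\xi_n$ for its expectation. From now on all functions on $\Omega$ are Borel, and real-valued ones are bounded. Put
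\[\textstyle\EE f=\mu\bigl(x\mapsto\int_0^1f(x,u)\,du\bigr),\]
so that $\EE f=\lim_n\EE^\xi_nf$ for all large $\xi$. A set $Z$ is \emph{null} if $\EE1_Z=0$. It always suffices to define an object on almost all boxes of one level. We identify $S\subseteq\omega$ with $S\times[0,1]$.

Given objects $o_m$, $m\in\omega$, on $\Omega$, we \emph{glue} them by using $o_{m(n)}$ on $\Omega^\zeta_n$, where $\zeta$ is large and $m(n)$ tends to infinity slowly.

\begin{Lemma}\label{glue}
Suppose that, for each $k\in\omega$, the functions $f_{k,m}$ are uniformly bounded and $\lim_m\EE f_{k,m}=a_k$. If $\zeta$ is large enough and $m(n)$ is slow enough, the glued functions $f_k$ satisfy $\EE f_k=a_k$ for all $k$.
\end{Lemma}
\begin{proof}
Take $\zeta$ such that $\lim_n\EE^\zeta_nf_{k,m}=\EE f_{k,m}$ for all $k,m$. For slow $m(n)$ and almost all $n$, we have $|\EE^\zeta_nf_{k,m(n)}-\EE f_{k,m(n)}|<1/m(n)$ whenever $k\le m(n)$.
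\end{proof}

In particular, a uniformly bounded sequence which is Cauchy for $\|f\|=(\EE f^2)^{1/2}$ converges to a glued function. Hence the Borel sets modulo null sets are complete in the measure metric, and so form a countably additive probability algebra. We use its space $L^2$ and its conditional expectations freely. Equations and inequalities between functions are understood in this algebra; thus $f=g$ means $\EE|f-g|=0$. For $f,g\ge0$ we write $f\ll g$ if the support of $f$ in this algebra is contained in that of $g$. Equivalently, $\EE(hf)>0$ implies $\EE(hg)>0$ for all $h\ge0$.

A \emph{local map} is a map $\pi:\Omega\to\Omega$ which sends almost every box of some level to itself and preserves its measure. It then does so at all higher levels, and $f\mapsto f\circ\pi$ preserves $\EE$ and $\ll$. A bijective local map is a \emph{local automorphism}. Boxes are standard atomless probability spaces. So a random experiment which is carried out separately for each box of a level can be realized by functions on the boxes themselves. We do this without further comment.

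\section{Tests}\label{sec-tests}
Let $\Fin$ be the set of nonempty finite subsets of $\omega$. A \emph{random set} is a function $t:\Omega\to\Fin$ such that, for some $\xi$ and almost all $n$, we have $t(z)\subseteq J^\xi_n$ for $z\in\Omega^\xi_n$. A \emph{pair} $(t,g)$ consists of a random set and a real-valued function. It defines the functional $[t,g]:f\mapsto\EE(g\cdot f\circ t)$ on $\ell^\infty(\Fin)$, for which we use the dual norm.

A \emph{test} is a real-valued function $\Lambda$ on the set of all pairs such that, for all pairs $(t_1,g_1),\dots,(t_l,g_l)$ and all $g_0$,
\begin{gather}
\textstyle\bigl|\sum_i\Lambda(t_i,g_i)\bigr|\le\bigl\|\sum_i[t_i,g_i]\bigr\|,\label{T1}\\
\textstyle\EE g_0^2+2\sum_i\Lambda(t_i,g_0g_i)+\sum_{i,j}\Lambda(t_i\cup t_j,g_ig_j)\ge0.\label{T2}
\end{gather}
Here $1\le i,j\le l$. By \eqref{T1}, $\Lambda(t,g)$ depends only on $[t,g]$, and does so linearly. Also $0\le\Lambda(t,g)\le\EE g$ for $g\ge0$. The tests form a compact space under pointwise convergence. For example, each $B\subseteq\omega$ gives a test
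\[I^B(t,g)=\EE(g\,1_{t\subseteq B}).\]

\begin{Lemma}\label{density}
Let $\Lambda$ and $\Lambda'$ be tests.
\begin{enumerate}\itemsep=0pt
\item[\rm(a)] Given countably many random sets, there is $\lambda:\Fin\to[0,1]$ such that $\Lambda(t,g)=\EE(g\cdot\lambda\circ t)$ for each of these $t$ and all $g$. We write $\Lambda_t$ for $\lambda\circ t$, which is determined in $L^2$ by $\Lambda$ and $t$.
\item[\rm(b)] $\Lambda_{t\circ\pi}=\Lambda_t\circ\pi$ for local maps $\pi$, and $\Lambda_{t'}\le\Lambda_t$ if $t\subseteq t'$.
\item[\rm(c)] $(\Lambda\Lambda')(t,g)=\EE(g\Lambda_t\Lambda'_t)$ defines a test.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a): Let $t_k$ be the random sets, and take a level which works for all of them. Choose a random set $t$ such that, for each $k$ and on almost all boxes, the law of $t$ is at least $2^{-k-1}$ times the law of $t_k$. Taking densities on each box, we see that every $[t_k,g]$ equals $[t,h\circ t]$ for some $h\in\ell^\infty(\Fin)$. The functional $h\circ t\mapsto\Lambda(t,h\circ t)$ is positive and dominated by $\EE$. Its Radon-Nikodym derivative is an $L^2$-limit of functions $h\circ t$ with $0\le h\le1$. By gluing, it is itself of this form, say $\lambda\circ t$. This $\lambda$ is as required.

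(b): The first statement follows from (a). For the second, apply \eqref{T2} to $(t,g)$ and $(t',-g)$ with $g_0=0$.

(c): Use (a) for the finitely many random sets involved. Then \eqref{T1} is clear. Put $t_0=\emptyset$ and $\lambda(\emptyset)=1$, and let $A(z)$ be the matrix $(\lambda(t_i(z)\cup t_j(z)))_{0\le i,j\le l}$. Apply \eqref{T2} with $(g_i(z))_i$ a unit eigenvector for the least eigenvalue where this is negative, and zero elsewhere. We find that $A+\eta\,\mathrm{Id}$ is everywhere positive semidefinite for some $\eta\ge0$ with $\EE\eta=0$. The same holds for $\Lambda'$. Entrywise products of positive semidefinite matrices are positive semidefinite, so $\Lambda\Lambda'$ satisfies \eqref{T2}.
\end{proof}

We write $\Lambda\le\Lambda'$ if $\Lambda_t\le\Lambda'_t$ for all $t$.

It is useful to put \eqref{T2} in algebraic form. Consider the real algebra with basis $\seq a$, $a\in[\omega]^{<\omega}$, product $\seq a\seq b=\seq{a\cup b}$, unit $\seq\emptyset$ and norm $\|\cdot\|_1$. A \emph{random polynomial} is a bounded function $V$ from $\Omega$ to this algebra which, on almost every box $\Omega^\xi_n$ of some level, involves only subsets of $J^\xi_n$. Write $V=g_0+V'$, where $V'$ has no constant term. Choose a pair $(t,g)$ such that $g\seq t$ and $V'$ have the same averages on these boxes, and put $\Lambda(V)=\EE g_0+\Lambda(t,g)$. By \eqref{T1} this is well defined and linear in $V$, depends only on the box averages of $V$, and satisfies $|\Lambda(V)|\le\EE\|V\|_1$. Moreover
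\begin{equation}\label{square}
\Lambda(V^2)\ge0.
\end{equation}
To see this, given $z$, sample $l$ independent terms $g_i\seq{t_i}$ with mean $V'(z)$ and $|g_i|\le\sup\|V\|_1$. The conditional mean of $(g_0+\frac1l\sum_ig_i\seq{t_i})^2$ is $V(z)^2+O(1/l)$, uniformly in $z$. Apply \eqref{T2} and let $l\to\infty$. In particular, the form $\Lambda(V_1V_2)$ satisfies the Cauchy-Schwarz inequality.

By a \emph{constraint} we mean a closed condition on finitely many of the values $\Phi(t,g)$ of an unknown function $\Phi$.

\begin{Lemma}\label{extend}
Let $N$ be suitable, and let $\cK\in N$ be a set of constraints containing all instances of \eqref{T1} and \eqref{T2}. If $\Phi$ is defined on the pairs in $N$ and satisfies $\cK\cap N$, then $\Phi$ extends to a test satisfying $\cK$.
\end{Lemma}
\begin{proof}
Work in the compact space $\prod_{(t,g)}[-\sup|g|,\sup|g|]$. Let $U$ be the set obtained by restricting finitely many coordinates from $N$ to closed rational intervals containing the values of $\Phi$. Then $U\in N$. If no point of $U$ satisfied $\cK$, a finite part of $\cK$ would witness this. By elementarity there would be such a part in $N$, contrary to the assumption on $\Phi$. So every such $U$ contains a solution of $\cK$. By compactness, so does their intersection.
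\end{proof}

\section{Large ideals of partitions}\label{sec-part}
A \emph{partition} $e$ divides almost every box of some level into finitely many Borel \emph{cells}. Let $E_e$ denote averaging over the cells, for functions and for random polynomials. On $L^2$ it is the conditional expectation onto a subspace $L^2(e)$. An \emph{$e$-pair} $(z,z')$ is obtained by choosing $z$ at random and then choosing $z'$ independently in the cell of $z$. It can be realized as a pair of local maps.

We write $d\le e$, and call $e$ \emph{coarser}, if after removal of a null subset of $\Omega$ every cell of $d$ lies in a cell of $e$. In this case $L^2(e)\subseteq L^2(d)$, and replacing $d$ by the common refinement $d\wedge e$ changes averages only by null errors.

An \emph{ideal} is a nonempty downward closed set $\cE$ of partitions in which every countable subset has an upper bound. The set of all partitions is an ideal, and so is the intersection of two ideals. A monotone real-valued function on an ideal is constant on all coarse enough members. Put $L^2(\cE)=\bigcap_{e\in\cE}L^2(e)$, and let $E_\cE$ be the conditional expectation onto this space. Considering $\|E_ef\|$, we see that for each $f$,
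\[E_ef=E_\cE f\quad\text{for all coarse enough }e\in\cE.\]

\begin{Lemma}\label{intersect}
If $\cE_0\supseteq\cE_1\supseteq\cdots$ are ideals, then $\cE=\bigcap_m\cE_m$ is an ideal, and $L^2(\cE)$ is the closure of $\bigcup_mL^2(\cE_m)$.
\end{Lemma}
\begin{proof}
Let $f$ be a function, and let countably many $d_i\in\cE$ be given, possibly none. Choose $e_m\in\cE_m$ above all $d_i$ with $E_{e_m}f=E_{\cE_m}f$. Choose $e^+_k\in\cE_k$ above all $e_m$ with $m\ge k$. Glue the $e_m$, together with the null sets witnessing these inequalities. By Lemma \ref{glue} we get $e$ with $d_i\le e\le e^+_k$ for all $i,k$, and with $\|E_ef\|=\lim_m\|E_{\cE_m}f\|$. Thus $e\in\cE$, and $\cE$ is an ideal. Also $\|E_\cE f\|\le\lim_m\|E_{\cE_m}f\|$ for every $f$, which gives the second assertion.
\end{proof}

Call an ideal $\cE$ \emph{large} if $L^2(\cD\cap\cE)$ is separable for every ideal $\cD$ such that $L^2(\cD)$ is separable. The ideal of all partitions is large, and by Lemma \ref{tower}(b) its space consists of the constants. So $L^2(\cE)$ is separable for every large $\cE$. Local automorphisms send large ideals to large ideals. By Lemma \ref{intersect}, countable intersections of large ideals are large.

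\begin{Lemma}\label{compact}
Let $\cE$ be large. For $e\in\cE$ let $Q_e$ be a set of functions bounded by $1$, with $Q_e\subseteq Q_d$ whenever $d\le e$. Suppose that
\begin{conds}
\cond{bounded} for every $\varepsilon>0$ there is $C$ such that, for each $e\in\cE$, some division $P$ of $\Omega$ into at most $C$ sets from the complete subalgebra generated by $Q_e$ puts all of $Q_e$ within $\varepsilon$ of $L^2(e\wedge P)$.
\end{conds}
Then $\cE'=\{d:\exists e\in\cE\ (d\le e\text{ and }Q_e\subseteq L^2(d))\}$ is a large ideal.
\end{Lemma}
\begin{proof}
Given $e\in\cE$, take $P_m$ as in \eqref{bounded} for $\varepsilon=1/m$, and put $e_m=e\wedge P_1\wedge\dots\wedge P_m$. Gluing the $e_m$ gives a partition $d$ below all of them, so $d\in\cE'$. If countably many $d_i\in\cE'$ are given, a single $e$ witnesses this for all of them. Then $d_i\le e_m$ for all $i,m$, and we can arrange $d_i\le d$. Hence $\cE'$ is an ideal.

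Let $L^2(\cD)$ be separable. As $\cE$ is large, we may assume $\cD\subseteq\cE$. Take a bounded $f\in L^2(\cD\cap\cE')$ and $e\in\cD$. The construction above yields $d\in\cD\cap\cE'$ with $\|f\|=\|E_df\|=\lim_m\|E_{e_m}f\|$. So $f$ is measurable with respect to the algebra generated by $L^2(e)$ and $Q_e$.

Let $R_{e,k}$ be the set of sums of $k$ terms, each the product of a member of $L^2(e)$ bounded by $k$ with at most $k$ members of $Q_e$. For each $\varepsilon>0$ there is thus a least $k$ such that $f$ is within $\varepsilon$ of $R_{e,k}$. This number is monotone in $e$, so it has a bound $k(f,\varepsilon)$ valid for all $e\in\cD$.

Suppose that $L^2(\cD\cap\cE')$ is not separable. Choose in it nonzero functions $f_\alpha$, $\alpha<\omega_1$, bounded by $1$, each with conditional expectation $0$ over the separable algebra generated by $L^2(\cD)$ and the earlier ones. Then $E_\cD(f_\alpha f_\beta)=0$ for $\alpha\ne\beta$. For some $\varepsilon$ and $k$, infinitely many of them, say $f_1,f_2,\dots$, satisfy $\|f_i\|\ge3\varepsilon$ and $k(f_i,\varepsilon)\le k$. Take $C$ as in \eqref{bounded} for $\varepsilon/k^3$.

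Given $l$, choose $e\in\cD$ with $E_e(f_if_j)=0$ for $i<j\le l$, and take the corresponding $P$. Replacing the factors from $Q_e$ by their conditional expectations shows that $R_{e,k}$ lies within $\varepsilon$ of $L^2(e\wedge P)$. So each $f_i$ is within $2\varepsilon$ of this space, and
\[\varepsilon^2\le\|E_{e\wedge P}f_i\|^2\le\EE|E_{e\wedge P}f_i|\le\sum_{A\in P}\|E_e(1_Af_i)\|.\]
For fixed $A$, the functions $a_i=E_e(1_Af_i)$, $i\le l$, satisfy
\[\textstyle\sum_i\|a_i\|^2=\EE(1_A\sum_ia_if_i)\le\|\sum_ia_if_i\|\le(\sum_i\|a_i\|^2)^{1/2}.\]
Hence $\sum_i\|a_i\|\le\sqrt l$. Altogether $l\varepsilon^2\le C\sqrt l$, which fails for large $l$.
\end{proof}

For the rest of this section fix a test $\Lambda$ and a random set $t$, and put $T=\seq t$. For a partition $e$ define the positive semidefinite form
\[K_e(g,g')=K^t_e(g,g')=\Lambda\bigl(E_e(gT)\,E_e(g'T)\bigr).\]
Let $(z,z')$ be an $e$-pair. Lemma \ref{density}(a), applied to $t(z)\cup t(z')$, gives
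\[K_e(g,g')=\EE\bigl(g(z)g'(z')\kappa_e(z,z')\bigr),\qquad\kappa_e(z,z')=\lambda(t(z)\cup t(z')).\]
The kernel $\kappa_e$ is symmetric with values in $[0,1]$. We also write $K_e$ for the operator which it defines on each cell, with the normalized measure. This operator has finite rank on each cell. Call $K_e(1,1)$ the \emph{energy} of $e$. We say that $e$ is \emph{flat} if $K_e(g,g)=0$ whenever $E_eg=0$.

\begin{Lemma}\label{energy}
Let $d\le e$.
\begin{enumerate}\itemsep=0pt
\item[\rm(a)] $K_d(g,g)\ge K_e(g,g)$ for all $g$.
\item[\rm(b)] If $d$ and $e$ have the same energy and $E_eg=0$, then $K_e(E_dg,g')=0$ for all $g'$.
\item[\rm(c)] If $d$ and $e$ have the same energy and $d$ is flat, then $e$ is flat.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a): The difference is $\Lambda((E_d(gT)-E_e(gT))^2)$.

(b): Put $h=E_dg$. Then $E_eh=0$, and we may assume $|h|\le1$. By \eqref{square},
\begin{align*}
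0&\le\Lambda\bigl((E_dT-E_eT-hE_e(hT))^2\bigr)+\Lambda\bigl((1-h^2)E_e(hT)^2\bigr)\\
&=K_d(1,1)-K_e(1,1)-K_e(h,h).
\end{align*}
So $K_e(h,h)=0$, and Cauchy-Schwarz applies.

(c): If $E_eg=0$ and $g'=g-E_dg$, then $K_e(g,g)=K_e(g',g')\le K_d(g',g')=0$.
\end{proof}

\begin{Lemma}\label{flat}
A partition $e$ is flat if and only if $\kappa_e(z,z')$ equals a function of the cell of $z$. In that case $\Lambda_t(z)\ll\kappa_e(z,z')$.
\end{Lemma}
\begin{proof}
Sufficiency is clear. Suppose that $e$ is flat. Put $k=K_e1$ and $h(z,z')=\kappa_e(z,z')-k(z')$. Let $V(z')$ be the average of $h(z,z')T(z)$ over $z$ in the cell of $z'$. For independent $z_1,z_2$ in that cell,
\[\Lambda(V^2)=\EE\bigl(h(z_1,z')h(z_2,z')\kappa_e(z_1,z_2)\bigr).\]
In each cell there are only finitely many functions $h(\cdot,z')$. Choose one which maximizes the average over $z_1,z_2$ on the right. The chosen functions form a $g$ with $E_eg=0$, and $\Lambda(V^2)\le K_e(g,g)=0$. By Cauchy-Schwarz, $0=\Lambda(VT)=\EE(h\kappa_e)=\EE h^2$. So $\kappa_e(z,z')=k(z')$. By symmetry $k(z)=k(z')$, that is, $k\in L^2(e)$.

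Put $m=E_e\Lambda_t$. For every $g$ which is constant on cells,
\[0\le\Lambda\bigl(g^2(E_eT-m)^2\bigr)=\EE\bigl(g^2(k-m^2)\bigr).\]
Hence $\Lambda_t\ll m^2\le k$.
\end{proof}

\begin{Lemma}\label{largeflat}
There is a large ideal $\cE$ such that, in every large ideal $\cD\subseteq\cE$, all coarse enough partitions are flat.
\end{Lemma}
\begin{proof}
Define the energy of an ideal to be the energy of its coarse enough members. By Lemma \ref{energy}(a), this is the least energy of a member, so it does not decrease when the ideal shrinks. Since large ideals are closed under countable intersections, some large $\cE$ has the greatest possible energy. Let $\cD\subseteq\cE$ be large. For $e\in\cD$ put
\[Q_e=\{f:|f|\le1\text{ and }(\EE(fg))^2\le K_e(g,g)\text{ for all }g\}.\]
These sets decrease as $e$ gets coarser. By Cauchy-Schwarz, $K_eg\in Q_e$ for every bounded $g$ with $E_eg^2\le1$.

We check \eqref{bounded}. On each cell $K_e$ has Hilbert-Schmidt norm at most $1$, so it has at most $\varepsilon^{-4}$ eigenvalues $\ge\varepsilon^2$. Let $v_i$, $1\le i\le\varepsilon^{-4}$, be corresponding orthonormal eigenfunctions on each cell, padded with zeros. As $|K_ev_i|\le1$, we have $|v_i|\le\varepsilon^{-2}$ and $K_ev_i\in Q_e$. For $f\in Q_e$ put $g=f-\sum_iE_e(fv_i)v_i$. Then
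\[\|g\|^4=(\EE(fg))^2\le K_e(g,g)\le\varepsilon^2\|g\|^2.\]
So $f$ is within $\varepsilon$ of a combination of the $K_ev_i$ whose coefficients are constant on cells and bounded by $\varepsilon^{-2}$. In the probability algebra, round the values of the $K_ev_i$ to within $\varepsilon^7$. This gives a division $P$, of size bounded in terms of $\varepsilon$, which puts $Q_e$ within $2\varepsilon$ of $L^2(e\wedge P)$.

The large ideal $\cD'\subseteq\cD$ given by Lemma \ref{compact} has the same energy as $\cD$, by the choice of $\cE$. Take $d\in\cD'$ of this energy. Every coarse enough $e\in\cD$ has the same energy and satisfies $d\le e$ and $Q_e\subseteq L^2(d)$. If $E_eg=0$, then Lemma \ref{energy}(b) and $K_eg\in L^2(d)$ give
\[K_e(g,g)=K_e(g-E_dg,g)=\EE\bigl((g-E_dg)K_eg\bigr)=0.\qedhere\]
\end{proof}

\section{Doublings}\label{sec-doub}
Consider a quadruple $\rho=(\alpha,\pi_0,\pi_1,\sigma)$, where $\alpha<\omega_1$, the $\pi_i$ are local maps and $\sigma:\Omega\to\{0,1\}$. For a pair $(t,g)$ put
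\[t^\rho=(t\circ\pi_0)\cup(t\circ\pi_1),\qquad g^\rho=\sigma\cdot(g\circ\pi_0).\]
We call $\rho$ a \emph{doubling} of \emph{height} $\alpha$ if
\begin{conds}
\cond{doub} for every test $\Lambda$ there is a test $\Phi$ such that $\Phi(t,g)=\Lambda(t^\rho,g^\rho)$ for all pairs $(t,g)\in M_\alpha$.
\end{conds}
It \emph{respects} a test $\Lambda$ if $\Lambda_t\circ\pi_0\ll\Lambda_{t^\rho}$ for all $t\in M_\alpha$. The \emph{trivial} doubling $(\alpha,\mathrm{id},\mathrm{id},1)$ respects every test.

\begin{Prop}\label{exists}
Suppose that $N$ is suitable, $\delta=\delta_N$, and $S=S_\delta$ block-splits $N$. Then there is a doubling $\rho=(\delta,\pi_0,\pi_1,\sigma)$ which respects all tests in $N$ and satisfies
\begin{conds}
\cond{cross} $\sigma=(1_{S^0}\circ\pi_0)(1_{S^1}\circ\pi_1)$;
\cond{match} $g\circ\pi_0=g\circ\pi_1$ and $\EE g^\rho=\frac14\EE g$ for all $g\in N$.
\end{conds}
\end{Prop}
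\begin{proof}
Let $\cE$ be the intersection of all large ideals which belong to $N$. It is large. Every function $g\in N$ lies in $L^2(\cE)$: for $|g|\le1$, apply Lemma \ref{compact} to the ideal of all partitions with $Q_e=\{g\}$. Conversely, the space of a large ideal in $N$ has a countable dense subset contained in $N$. So by Lemma \ref{intersect}, $L^2(\cE)$ is the closure of the functions in $N$. Lemma \ref{tower}(d) now gives $E_\cE1_S=\frac12$.

Let $\Gamma=\{\gamma_j:j\in\omega\}$ be the group of local automorphisms in $N$, with $\gamma_0=\mathrm{id}$. It leaves $\cE$ invariant. By Lemma \ref{tower}(d), the boxes of a given level $\xi<\delta$ which meet both $S^0$ and $S^1$ have null union. Hence $1_S\circ\gamma=1_S$ for $\gamma\in\Gamma$.

Using Lemma \ref{largeflat} in $N$, choose $e_0\in\cE$ so coarse that $E_{e_0}1_S=\frac12$ and, for all $\Lambda,t\in N$, the partition $e_0$ is flat and has the energy of $\cE$. Choose $e_{i+1}\in\cE$ above $\gamma_0e_i,\dots,\gamma_ie_i$, and $e_\infty\in\cE$ above all $e_i$.

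To obtain invariance under $\Gamma$ we average these partitions. Pass to $\Omega\times[0,1]$, to which the preceding sections apply because $[0,1]^2$ and $[0,1]$ are isomorphic measure spaces. Functions on $\Omega$ ignore the new coordinate, and $\Gamma$ fixes it. For $l\ge1$, cut the new coordinate into $l$ equal intervals, and define four partitions by using, on the $i$-th interval,
\[e_0,\qquad e_i,\qquad e_{i+1},\qquad e_\infty\]
respectively. Glue each of these four sequences, with the same slow $l=l(n)$. Call the results $e^-,e,e',e^+$. By Lemma \ref{glue} we may assume
\[e^-\le e\le e^+,\qquad\gamma e\le e'\quad(\gamma\in\Gamma),\]
since for $\gamma_j$ and fixed $l$ the exceptional set has measure at most $j/l$. When projected to $\Omega$, an $e^-$-pair is an $e_0$-pair and an $e^+$-pair is an $e_\infty$-pair. The projected laws of an $e$-pair and an $e'$-pair differ by at most $2/l(n)$ in norm on the $n$-th box.

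Let $(\pi_0,\pi_1)$ realize the projection of an $e$-pair, and define $\sigma$ by \eqref{cross}. Each $g\in N$ lies in $L^2(e^+)\subseteq L^2(e)$, and $E_e1_S=E_eE_{e^-}1_S=\frac12$. This gives \eqref{match}. For $\Lambda,t\in N$, the partition $e^-$ is flat by Lemma \ref{flat}, and has the same energy as $e^+$. By Lemma \ref{energy}, $e$ is flat too. By Lemma \ref{flat} again, $\rho$ respects $\Lambda$.

It remains to prove \eqref{doub}. Let $\Lambda$ be any test, not necessarily in $N$. For $(t,g)\in N$ put
\[\Phi(t,g)=\Lambda(t^\rho,g^\rho)=K^t_e(g1_{S^0},1_{S^1}).\]
By Lemma \ref{extend} it suffices to check the instances of \eqref{T1} and \eqref{T2} which lie in $N$. For \eqref{T2}, apply the same inequality for $\Lambda$ to the $t_i^\rho$ and $g_i^\rho$, and use $\EE(g_0^\rho)^2\le\EE g_0^2$.

\begin{Claim}\label{invariant}
Suppose that $t,t',A,A'\in N$ and $\gamma\in\Gamma$ satisfy $1_{A'}\circ\gamma=1_A$, and that $t'\circ\gamma=t$ on $A$ off a null set. Then $\Phi(t,1_A)=\Phi(t',1_{A'})$.
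\end{Claim}
\begin{proof}
For all $g$, Lemma \ref{energy}(a) gives
\[K^{t'\circ\gamma}_e(g\circ\gamma,g\circ\gamma)=K^{t'}_{\gamma e}(g,g)\ge K^{t'}_{e'}(g,g)=K^{t'}_e(g,g).\]
The same argument with $\gamma^{-1}$ gives the reverse inequality. By polarization and $1_S\circ\gamma=1_S$, we get $\Phi(t',1_{A'})=\Phi(t'\circ\gamma,1_A)$. The last value is $\Phi(t,1_A)$, because $1_A\circ\pi_0=1_A\circ\pi_1$.
\end{proof}

Now consider finitely many pairs $(t_i,g_i)\in N$. After a rational rescaling, assume $\sum_i\sup|g_i|\le1$. Fix a level $\xi\in N$ which works for all $t_i$; after null changes it works on every box. Let $W$ be the set of sequences $w=\seq{w_n}\in N$ in which $w_n$ is a measure of mass at most $1$ on the nonempty subsets of $J^\xi_n$. A pair $(t,g)\in N$ of this level with $0\le g\le1$ defines $w(t,g)\in W$ by $w(t,g)_n(a)=\EE^\xi_n(g1_{t=a})$.

Every $w\in W$ has the form $w(t,1_A)$ with $t,A\in N$. By the isomorphism theorem for standard atomless measure spaces, any two such representations are related as in Claim \ref{invariant}. So we may define $\ell(w)=\Phi(t,1_A)$ and $|w|=\EE1_A$. Then $0\le\ell(w)\le|w|$. If $w,w',w+w'\in W$, we can represent $w$ and $w'$ with the same $t$ and disjoint sets, so $\ell(w+w')=\ell(w)+\ell(w')$. It follows that $\ell$ preserves rational convex combinations. Approximating $g$ from below by $\frac1l\sum_{j=1}^l1_{g\ge j/l}$, we obtain $\Phi(t,g)=\ell(w(t,g))$.

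Subtract from $\sum_iw(t_i,g_i^+)$ and $\sum_iw(t_i,g_i^-)$ their pointwise minimum. This leaves disjointly supported $w^+,w^-\in W$, and
\[\textstyle\bigl|\sum_i\Phi(t_i,g_i)\bigr|=|\ell(w^+)-\ell(w^-)|\le|w^+|+|w^-|=\bigl\|\sum_i[t_i,g_i]\bigr\|.\qedhere\]
\end{proof}

\section{Destroying a mad family under CH}\label{sec-forcing}
We say that a poset $\PP$ \emph{preserves $\bar S$} if the following holds for all large $\chi$. Whenever $N\prec\cH(\chi)$ is countable, $\PP,\bar S\in N$ and $S_{N\cap\omega_1}$ block-splits $N$, every $p\in\PP\cap N$ has an $(N,\PP)$-generic extension which forces that $S_{N\cap\omega_1}$ block-splits $N[\dot G]$.

We also use Shelah's $\aleph_2$-properness isomorphism condition, or $\aleph_2$-p.i.c.\ \cite[VIII, \S2]{PIF}. It is a consequence of the following statement, where $<^*$ is a well-ordering of $\cH(\chi)$.
\begin{conds}
\cond{pic} If $N,N'\prec(\cH(\chi),\in,<^*)$ are countable and contain $\PP$, and $j:N\to N'$ is an isomorphism fixing $N\cap N'$ pointwise, then every $p\in\PP\cap N$ has an extension below $j(p)$ which is generic for both models and forces $r\in\dot G\leftrightarrow j(r)\in\dot G$ for all $r\in\PP\cap N$.
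\end{conds}

\begin{Thm}\label{step}
{\rm(CH)} There is a proper $\aleph_2$-p.i.c.\ poset $\PP$ of size at most $2^{\aleph_1}$ which preserves $\bar S$ and adds an infinite set almost disjoint from all members of $\cA$.
\end{Thm}

We define $\PP$ and then prove the theorem through Lemmas \ref{top} to \ref{piclemma}.

Let $\cF$ be the countably complete filter on the set of doublings generated by the sets $\{\rho:\rho\text{ respects }\Lambda\}$, for tests $\Lambda$. Every trivial doubling belongs to all members of $\cF$. A condition is a tuple
\[p=\bigl(s_p,\,B_p,\,\Lambda^p,\,\seq{(\rho_i,\cY_i,F_i):i<l}\bigr),\qquad l\in\omega,\]
with the following properties.
\begin{conds}
\cond{P1} $s_p\subseteq\omega$ is finite, $B_p\subseteq\omega$, and $\Lambda^p\le I^{B_p}$ is a test.
\cond{P2} The $\rho_i$ are doublings of strictly increasing heights $\alpha_i$. Each $\cY_i$ is a countable family of subsets of $M_{\alpha_i}$ closed under pairwise intersections, and $F_i\in\cF$.
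\cond{P3} If $i\le j$, then $\rho_j\in F_i$. If $i<j$, then $(\rho_i,\cY_i)\in M_{\alpha_j}$ and $F_i$ includes a member of $\cY_j$.
\cond{P4} $\Lambda^p(t_p,g_p)>0$. Here $(t_p,g_p)$ is obtained from the pair $t(x,u)=\{x\}$, $g=1$ by applying $\rho_0,\dots,\rho_{l-1}$ in this order.
\end{conds}
We put $q\le p$ if
\begin{conds}
\cond{O1} $s_q$ end-extends $s_p$, $s_q\setminus s_p\subseteq B_p$, $B_q\subseteq B_p$ and $\Lambda^q\le\Lambda^p$;
\cond{O2} for each triple $(\rho,\cY,F)$ of $p$, there is a triple $(\rho,\cY,F')$ of $q$ with $F'\subseteq F$.
\end{conds}

By CH, $|\PP|\le2^{\aleph_1}$. The random set $t_p$ consists of the first coordinates of finitely many local maps. So if $\mu(A)=0$, then $t_p$ meets $A$ only on a null set. We may therefore extend $p$ by replacing $B_p$ and $\Lambda^p$ with $B_p\setminus A$ and $\Lambda^pI^{\omega\setminus A}$. For the same reason $B_p$ is not null, and in particular it is infinite. Hence $\bigcup_{p\in G}s_p$ is infinite and almost disjoint from every member of $\cA$.

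For suitable $N$ put
\[F_N=\textstyle\bigcap(\cF\cap N),\qquad\cY_N=\{F\cap M_{\delta_N}:F\in\cF\cap N\}.\]
Thus $F_N$ is the set of doublings which respect all tests in $N$. We say that $q$ \emph{marks} $N$ if it has a triple $(\rho,\cY_N,F)$ in which $\rho$ has height $\delta_N$ and $F\subseteq F_N$. Every extension of $q$ then marks $N$ with the same doubling.

\begin{Lemma}\label{top}
Let $N$ be suitable and $p\in\PP\cap N$. Let $\rho$ be the trivial doubling of height $\delta_N$, or a doubling given by Proposition \ref{exists}. If $F\in\cF$ and $\rho\in F\subseteq F_N$, then appending $(\rho,\cY_N,F)$ to $p$ gives a condition.
\end{Lemma}
\begin{proof}
Only \eqref{P4} needs checking. The function $g_p\Lambda^p_{t_p}$ can be taken in $N$ and has positive expectation. So $\EE(g_p^\rho\cdot\Lambda^p_{t_p}\circ\pi_0)>0$, by \eqref{match} in the nontrivial case. Since $\rho$ respects $\Lambda^p$, we get $\Lambda^p(t_p^\rho,g_p^\rho)>0$.
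\end{proof}

We fix some notation for a condition $q$ with triples $(\rho_i,\cY_i,F_i)$, $i<l$, which marks $N$ at position $k$. Put $\delta=\delta_N$. Let $(\bar t,\bar g)\in N$ be the pair obtained as in \eqref{P4} from $\rho_0,\dots,\rho_{k-1}$. For $(t,g)\in N$, let $(t^*,g^*)$ be the result of applying $\rho_k,\dots,\rho_{l-1}$. Thus $(t_q,g_q)=(\bar t^*,\bar g^*)$. The composition $\pi$ of the maps $\pi_0$ of these doublings satisfies $t\circ\pi\subseteq t^*$ and $(gh)^*=g^*\cdot(h\circ\pi)$.

By \eqref{P3}, each $\rho_j$ with $j\ge k$ is applied to a pair in $M_{\alpha_j}$ and belongs to $F_N$. Hence
\begin{equation}\label{respect}
\Lambda_t\circ\pi\ll\Lambda_{t^*}\quad\text{for all }\Lambda,t\in N.
\end{equation}
Applying \eqref{doub} to $\rho_{l-1},\dots,\rho_k$ in turn, we also find a test $\Phi$ with
\begin{equation}\label{Phi}
\Phi(t,g)=\Lambda^q(t^*,g^*)\quad\text{for all }(t,g)\in N.
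\end{equation}
For a test $\Psi$ and a condition $r$ write $\Psi[r]=\Psi(t_r,g_r\Lambda^r_{t_r})$.

\begin{Lemma}\label{amalgam}
There is $\bar p\in\PP\cap N$ of the form $(s_q,\omega,I^\omega,\seq{(\rho_i,\cY_i,\bar F_i):i<k})$ with the following property. If $r\in N$, $r\le\bar p$, $s_r\setminus s_q\subseteq B_q$ and $\Phi[r]>0$, then $r$ is compatible with $q$.
\end{Lemma}
\begin{proof}
For $i<k$, the set $F_i$ includes a member of $\cY_N$. So there is $\bar F_i\in\cF\cap N$ with $\bar F_i\cap M_\delta\subseteq F_i$. Enlarge $\bar F_i$ so that it contains $\rho_j$ for $i\le j<k$ and includes, for $i<j<k$, a member of $\cY_j$ which is included in $F_i$. This keeps the stated properties and makes \eqref{P3} true for $\bar p$. As $\EE\bar g\ge\Phi(\bar t,\bar g)>0$, $\bar p$ is a condition.

Given $r$, we form a common extension whose first three entries are $s_r$, $B_r\cap B_q$ and $\Lambda^r\Lambda^q$. List first the triples of $r$, replacing $(\rho_i,\cY_i,F)$ by $(\rho_i,\cY_i,F\cap F_i)$ for $i<k$. Then list the triples of $q$ from position $k$ on.

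We check \eqref{P3}. The replacements do not change $F\cap M_\delta$, since $F\subseteq\bar F_i$. So \eqref{P3} holds within the first part. Every third coordinate $F$ occurring in $r$ satisfies $F\cap M_\delta\in\cY_N$ and $F\supseteq F_k$. Together with \eqref{P3} for $q$ and the closure of the $\cY_j$ under intersections, this gives \eqref{P3} between the two parts.

Finally, by \eqref{Phi},
\[0<\Phi[r]=\EE\bigl(g_r^*\cdot(\Lambda^r_{t_r}\circ\pi)\cdot\Lambda^q_{t_r^*}\bigr).\]
By \eqref{respect} it follows that $\EE(g_r^*\Lambda^r_{t_r^*}\Lambda^q_{t_r^*})>0$, which is \eqref{P4}.
\end{proof}

\begin{Lemma}\label{generic}
If $q$ marks $N$, then $q$ is $(N,\PP)$-generic. If $S_\delta$ block-splits $N$ and $q$ marks $N$ with a doubling given by Proposition \ref{exists}, then $q$ forces that $S_\delta$ block-splits $N[\dot G]$.
\end{Lemma}
\begin{proof}
Let $y$ be the conditional expectation of $\bar g\Phi_{\bar t}$ onto the closure of the functions in $N$. Then $0\le y\le1$ and $\EE y=\Lambda^q(t_q,g_q)>0$. Choose a rational $\varepsilon>0$ and $h\in N$ with $0\le h\le1$, $\|y-h\|\le\varepsilon$ and $\EE(yh)>3\varepsilon$. Let $\cC\in N$ be the compact set of tests $\Psi$ such that
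\[|\Psi(\bar t,\bar gg)-\EE(hg)|\le\varepsilon\quad\text{whenever }|g|\le1.\]
The test $\Phi$ satisfies these constraints for $g\in N$. By Lemma \ref{extend} we may assume $\Phi\in\cC$, without affecting \eqref{Phi}.

For $B\subseteq\omega$ put $f_B=h\,1_{\bar t\subseteq B}$. Let $\rho=\rho_k$. Since $\Lambda^q\le I^{B_q}$ and local maps preserve $\EE$,
\[3\varepsilon<\Phi(\bar t,\bar gh)\le\EE\bigl(h^*1_{\bar t^*\subseteq B_q}\bigr)\le\EE\bigl(h^\rho1_{\bar t^\rho\subseteq B_q}\bigr).\]
The last term is at most $\EE f_{B_q}$. If $\rho$ comes from Proposition \ref{exists}, then \eqref{cross} and $h\circ\pi_0=h\circ\pi_1$ give more:
\begin{equation}\label{both}
\EE\bigl(f_{B_q}1_{S^i_\delta}\bigr)>3\varepsilon\quad\text{for }i=0,1.
\end{equation}

\begin{Claim}\label{finite}
Let $D\subseteq\PP$ be dense. For all large $\xi$ and almost all $n$, there is a finite set $R\subseteq D$ of extensions of $\bar p$ with the following property. Whenever $\Psi\in\cC$ and $\EE^\xi_nf_B\ge2\varepsilon$, some $r\in R$ satisfies $s_r\setminus s_q\subseteq B$ and $\Psi[r]>0$.
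\end{Claim}
\begin{proof}
For $r\in D$ below $\bar p$, the set
\[O_r=\{(B,\Psi)\in\mathcal P(\omega)\times\cC:s_r\setminus s_q\subseteq B\text{ and }\Psi[r]>0\}\]
is open. Let $K$ be the projection to $\mathcal P(\omega)$ of the complement of $\bigcup_rO_r$. It is compact.

Suppose that $(B,\Psi)$ lies in no $O_r$. Then $\Psi(\bar t,\bar g1_{\bar t\subseteq B})=0$. For otherwise, replacing $\omega$ and $I^\omega$ in $\bar p$ by $B$ and $\Psi I^B$ gives a condition. An extension $r\in D$ of it has $s_r\setminus s_q\subseteq B$ and $\Lambda^r\le\Psi$. So $\Psi[r]\ge\EE(g_r(\Lambda^r_{t_r})^2)>0$, a contradiction.

By the definition of $\cC$, we conclude that $\EE f_B\le\varepsilon$ for all $B\in K$. By Lemma \ref{tower}(c), for all large $\xi$ and almost all $n$, the closed set $\{B:\EE^\xi_nf_B\ge2\varepsilon\}$ misses $K$. Its product with $\cC$ is then covered by finitely many $O_r$.
\end{proof}

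The statement of the claim involves only $D$ and parameters from $N$. So for dense $D\in N$ we can take $\xi$ and the sets $R$ in $N$. Since $\EE f_{B_q}>3\varepsilon$, infinitely many $n$ satisfy $\EE^\xi_nf_{B_q}\ge2\varepsilon$. The claim for $(B_q,\Phi)$ and Lemma \ref{amalgam} now give a member of $D\cap N$ compatible with $q$. The same holds for every extension of $q$, so $q$ is generic.

For the second assertion, fix $i<2$ and a name $\dot u\in N$ for an admissible sequence. Let $D_m$ be the dense set of conditions which, for some $j\ge m$, decide $\dot u_j$ to be a set with minimum at least $m$. In $N$, choose one $\xi$ which works in the claim for all $D_m$. Then choose in $N$ a function $m(n)\to\infty$ and, for almost all $n$, sets $R_n\subseteq D_{m(n)}$ as in the claim. Let $U_n$ be the union of $J^\xi_n$ and of one such decided value for each $r\in R_n$. We can take $\seq{U_n}\in N$, and $\min U_n\to\infty$.

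Apply Lemma \ref{tower}(d) with $u_x=U_n$ for $x\in J^\xi_n$, and $u_x=\{x\}$ for the remaining $x$. It shows that, up to a null set, $S^i_\delta$ is the union of the $J^\xi_n$ with $U_n\subseteq S^i_\delta$. By \eqref{both}, infinitely many of these $n$ satisfy $\EE^\xi_nf_{B_q}\ge2\varepsilon$. For each of them, $q$ is compatible with some $r\in R_n$, and $r$ forces $\dot u_j\subseteq S^i_\delta$ for some $j\ge m(n)$. Again this applies to every extension of $q$. So $q$ forces that infinitely many $\dot u_j$ are contained in $S^i_\delta$.
\end{proof}

\begin{Lemma}\label{piclemma}
$\PP$ satisfies \eqref{pic}.
\end{Lemma}
\begin{proof}
Using the $<^*$-least parameters which define $\PP$, we may assume that $N$ and $N'$ are suitable. The map $j$ fixes every hereditarily countable member of $N$. So the two models have the same $\delta$, $j(F)\cap M_\delta=F\cap M_\delta$ for $F\in\cF\cap N$, and $\cY_N=\cY_{N'}$. Let $q_0$ be obtained by appending $(\rho,\cY_N,F_N\cap F_{N'})$ to $p$, with $\rho$ trivial of height $\delta$. It marks both models, so it is generic for both.

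Suppose that $r\in N$ and $q\le q_0,r$. We show that $q$ is compatible with $j(r)$. The conditions $r$ and $j(r)$ differ only in their tests and in the third coordinates $F$ of their triples. Intersect the corresponding coordinates of $q$ with the sets $j(F)$, and multiply $\Lambda^q$ by $\Lambda'=j(\Lambda^r)$. Traces on $M_\delta$ do not change, and $j(F)\supseteq F_k$, so \eqref{P3} is kept as in Lemma \ref{amalgam}. The function $\Lambda^r_{\bar t}$ has a code in $M_\delta$, so it equals $\Lambda'_{\bar t}$. By Lemma \ref{density}(b), and \eqref{respect} for $N'$,
\[\Lambda^q_{t_q}\le\Lambda^r_{t_q}\le\Lambda^r_{\bar t}\circ\pi=\Lambda'_{\bar t}\circ\pi\ll\Lambda'_{t_q}.\]
Hence \eqref{P4} is kept too.

It follows that $q_0$ forces $r\in\dot G\to j(r)\in\dot G$, and the converse is symmetric. A common extension of $q_0$ and $j(p)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
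The size of $\PP$ and the new set were treated after the definition. A model containing $\PP$ and $\bar S$ is suitable for some choice of the remaining parameters which defines $\PP$. Lemmas \ref{top} and \ref{generic} give properness when used with trivial doublings, and preservation of $\bar S$ when used with Proposition \ref{exists}. Lemma \ref{piclemma} gives the $\aleph_2$-p.i.c.
\end{proof}

\section{The consistency of $\gb=\gs=\aleph_1\ \land\ \ga=\aleph_2$}\label{sec-iter}
The next lemma is of a familiar kind (compare \cite[XVIII, \S3]{PIF}). We include the argument.

\begin{Lemma}\label{iterate}
A countable support iteration of proper posets which preserve $\bar S$ preserves $\bar S$.
\end{Lemma}
\begin{proof}
Let $N$ contain $\bar S$ and the iteration, and suppose that $S=S_{N\cap\omega_1}$ block-splits $N$. Call $q\in\PP_\beta$ \emph{good} if it is $(N,\PP_\beta)$-generic and forces that $S$ block-splits $N[\dot G_\beta]$. We prove the following by induction on $\gamma\in N$.
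\begin{conds}
\cond{ind} Let $\beta\in N\cap\gamma$, let $q\in\PP_\beta$ be good, and suppose that $q$ forces $\dot p\in\PP_\gamma\cap N$ and $\dot p\restr\beta\in\dot G_\beta$. Then some good $q^+\in\PP_\gamma$ with $q^+\restr\beta=q$ forces $\dot p\in\dot G_\gamma$.
\end{conds}
At a successor $\gamma=\eta+1$, use the induction hypothesis to reach $\eta$. Then apply the assumption on the last iterand to $N[G_\eta]$, which has the same countable ordinals as $N$.

For limit $\gamma$, choose $\beta=\gamma_0<\gamma_1<\cdots$ in $N$, cofinal in $N\cap\gamma$. List the dense open subsets of $\PP_\gamma$ in $N$ as $D_n$. List as $(\dot u^n,i_n)$, with infinite repetitions, all couples of a $\PP_\gamma$-name in $N$ for an admissible sequence and an $i<2$. Starting with $q$ and $\dot p$, we construct good $q_n\in\PP_{\gamma_n}$ and $\PP_{\gamma_n}$-names $\dot p_n$ related as in \eqref{ind}.

Suppose $q_n\in G_{\gamma_n}$. In $N[G_{\gamma_n}]$, choose a decreasing sequence $\seq{r_m}$ in $D_n$ below $p_n$, with $r_m\restr\gamma_n\in G_{\gamma_n}$, such that $r_m$ decides some $\dot u^n_j$ with $j\ge m$ to be a set $a_m$ with $\min a_m\ge m$. As $S$ block-splits $\seq{a_m}$, there is $m\ge n$ with $a_m\subseteq S^{i_n}$. Let $\dot p_{n+1}$ name this $r_m$, which lies in $N$ by genericity. The induction hypothesis gives a good $q_{n+1}$ with $q_{n+1}\restr\gamma_n=q_n$ which forces $\dot p_{n+1}\restr\gamma_{n+1}\in\dot G_{\gamma_{n+1}}$.

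As in the proof of the iteration theorem for properness, $q^+=\bigcup_nq_n$ forces all $\dot p_n$ into $\dot G_\gamma$. So $q^+$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{destroy}]
Choose $\bar S$ so that $S_\delta$ block-splits $M_\delta$ for every $\delta$. Then $S_{N\cap\omega_1}$ block-splits every countable $N\prec\cH(\chi)$ which contains $\seq{M_\alpha:\alpha<\omega_1}$. Any condition and any name lie in such a model. Therefore every poset which preserves $\bar S$ forces that
\begin{conds}
\cond{final} each admissible sequence is block-split by some $S_\delta$.
\end{conds}
Applied to sequences of singletons, \eqref{final} shows that the $S_\delta$ form a splitting family. It also shows that the functions $k\mapsto\min(S_\delta\setminus k)$ are unbounded. Indeed, if $f\ge\mathrm{id}$ dominated all of them, each $S_\delta$ would meet almost all intervals $[k,f(k)]$. So the poset of Theorem \ref{step} is as required.
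\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\bar S$ in the ground model as in the preceding proof. We use the following theorem of Shelah \cite[VIII, \S2]{PIF}: under CH, a countable support iteration of length at most $\omega_2$ of proper $\aleph_2$-p.i.c.\ posets has the $\aleph_2$-c.c., and it preserves CH if its length is less than $\omega_2$.

Define a countable support iteration $\seq{\PP_\alpha,\dot{\mathbb Q}_\alpha:\alpha<\omega_2}$ in which $\dot{\mathbb Q}_\alpha$ is the poset of Theorem \ref{step} for $\bar S$ and an infinite almost disjoint family $\dot\cA_\alpha$. By induction, for $\alpha<\omega_2$ the poset $\PP_\alpha$ is proper and $\aleph_2$-c.c., has a dense subset of size at most $\aleph_2$, and forces CH and $2^{\aleph_1}=\aleph_2$. So the construction can be continued. The limit $\PP_{\omega_2}$ preserves cardinals and forces $\gc\le\aleph_2$.

By the chain condition, every almost disjoint family of size $\aleph_1$ in the final model appears in an intermediate one. By the usual bookkeeping, we arrange that it is $\cA_\alpha$ for some $\alpha$. It is then not maximal, so $\ga=\gc=\aleph_2$. By Lemma \ref{iterate}, $\PP_{\omega_2}$ preserves $\bar S$. Hence \eqref{final} holds in the final model, and $\gb=\gs=\aleph_1$ there.
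\end{proof}

\section{Summary and open problems}\label{sec-problems}
By \cite{PG}, a dominating family of size $\aleph_1$ yields a mad family of size $\aleph_1$. By Theorem \ref{main}, an unbounded family and a splitting family of that size do not. So a derivation of $\ga=\aleph_1$ from an axiom for the Cohen model has to use more than the values of $\gb$ and $\gs$. We do not claim that our model satisfies $\mathrm{HP}(\aleph_2)$, and the first problem of \cite{BF} is not decided here.

Our iteration needs CH at every stage, which limits the continuum to $\aleph_2$.
\begin{Problem}
Is $\gb=\gs=\aleph_1$ consistent with $\ga>\aleph_2$?
\end{Problem}
We preserved one unbounded family, fixed in advance. In the Cohen model the shrinking number $\gb^*$ studied in \cite{BF} is $\aleph_1$, that is, every unbounded family has an unbounded subfamily of size $\aleph_1$.
\begin{Problem}
Is $\gb^*=\gs=\aleph_1<\ga$ consistent?
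\end{Problem}

\end{document}
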